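\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Lang's conjecture for surfaces of log general type]
{Bloch's principle and Lang's conjecture for surfaces of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \emph{Mathematics Subject Classification}: Primary 32Q45; Secondary 32H30, 14J29}

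\begin{abstract}
We prove a second main theorem, truncated at level one, for holomorphic discs in a surface of log general type. Its error term depends on the map only through the image of the centre. Every such surface is therefore Kobayashi hyperbolic modulo a curve, as Lang conjectured. This strengthens, and uses, the recent work of Guo, Hou and Xie on entire curves. We also obtain the metric form of Campana's orbifold conjecture for highly ramified discs in surfaces, and a criterion for pseudo-Kobayashi hyperbolicity of fibred varieties of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be a smooth complex quasi-projective variety with Kobayashi pseudodistance $d_U$. We say that $U$ is \emph{hyperbolic modulo} a closed set $Z$ if $d_U(x,y)>0$ whenever $x\ne y$ and $x\notin Z$. It is \emph{pseudo-Kobayashi hyperbolic} if this holds for a proper Zariski closed subset $Z$. Since $d_U$ vanishes along every entire curve, that is, every nonconstant holomorphic map $\C\to U$, all entire curves then lie in $Z$. The Green--Griffiths--Lang conjecture is thus a consequence of the following one (see \cite[Conjecture VIII.1.4]{Lang} for the projective case).

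\medskip
\noindent{\bf Lang's conjecture.} {\it Let $X$ be a smooth projective variety and $D$ a simple normal crossing divisor on $X$, possibly zero. If $K_X+D$ is big, then $X\setminus D$ is pseudo-Kobayashi hyperbolic.}
\medskip

The expectation that a theorem on entire curves has a counterpart for maps from the unit disc $\D$ is known as \emph{Bloch's principle}. For a compact manifold without entire curves it is Brody's lemma \cite{Brody}. That lemma does not suffice when there is an exceptional set: discs centred far from $Z$ may have their large derivatives close to $Z$, and rescaling then yields only a curve inside $Z$. For subvarieties of general type of abelian varieties, the conjecture is a theorem of Yamanoi \cite{Yam}.

Much more is known about entire curves. Ru and Wang \cite{RW} proved inequalities of the type of Vojta's abc conjecture for entire curves that are highly ramified over the boundary of a toric variety, and deduced cases of Campana's conjecture for finite covers of such varieties. Guo, Hou and Xie have recently proved the Green--Griffiths--Lang conjecture for surfaces of log general type \cite{GHX}, and Vojta's abc conjecture for entire curves in surfaces \cite{GHX2}. In these inequalities the exceptional radii depend on the map. A bound for the Kobayashi metric requires an inequality that is uniform in the map, and our main result is of this kind.

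Embed $X$ in a projective space and let $\omega$ be the Fubini--Study form, normalized so that lines have area one. For a holomorphic map $f:\D\to X$ write $f^*\omega=\|f'\|^2\,dx\wedge dy$. If $f(0)\notin D$ and $r<1$, put
\[
T_f(r)=\int_{|z|<r}\log\frac r{|z|}\,f^*\omega,\qquad
N^{(1)}_f(D,r)=\sum_{|z|<r,\ f(z)\in D}\log\frac r{|z|}.
\]
For an effective divisor $E$ let $\lambda_E=-\log\|\sigma_E\|$, where $\sigma_E$ is the canonical section and the smooth metric is scaled so that $\lambda_E\ge0$.

\begin{mainthm}
Let $X$ be a smooth projective surface and $D$ a simple normal crossing divisor, possibly zero, with $K_X+D$ big. There are a reduced divisor $Z\supset D$ and a constant $c$ such that
\begin{itemize}
\item[(i)] $\displaystyle T_f(r)\le c\Big(N_f^{(1)}(D,R)+\lambda_Z(f(0))+\log\frac{2R}{R-r}\Big)$, and
\item[(ii)] $\displaystyle \log\big(R\,\|f'(0)\|\big)\le c\big(N_f^{(1)}(D,R)+\lambda_Z(f(0))+1\big)$
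\end{itemize}
for all $0<r<R<1$ and every holomorphic map $f:\D\to X$ with $f(0)\notin Z$. If $D=0$, one can take for $Z$ the union of the rational and elliptic curves of $X$.
\end{mainthm}

Here a curve is rational or elliptic if its normalization has genus zero or one. For maps omitting $D$, parts (i) and (ii) are two-dimensional analogues of the theorems of Schottky and Landau.

The proof depends on the preprint \cite{GHX}, through the two statements recalled in Theorem \ref{GHX} below. We also follow the plan of their weak second main theorem \cite[\S21]{GHX}: Duval's theorem controls the area away from a divisor, and a covering estimate with coefficient one controls the area near it. Their estimate (21.2) and Proposition 21.1 are the closest earlier results. Our version of the second step is Theorem \ref{abc}. It rests on the Poincar\'e metric of a punctured disc, in the tradition of Ahlfors' method, and it needs no information on the derivatives of the map at the centre. It also applies to discs that only approach a surface inside a larger variety.

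The first consequence is Lang's conjecture in dimension two.

\begin{theorem}\label{lang}
Every smooth quasi-projective surface of log general type is pseudo-Kobayashi hyperbolic. On a smooth projective surface $X$ of general type, distinct points $x,y$ satisfy $d_X(x,y)=0$ if and only if they are joined by a chain of rational and elliptic curves.
\end{theorem}

Pseudo-Kobayashi hyperbolic projective varieties are of general type \cite{QT}, so the two properties are equivalent for projective surfaces.

We turn to orbifolds. Let $\Delta=\sum(1-1/m_i)D_i$ have support $D=\sum D_i$. An \emph{orbifold disc} is a holomorphic map $f:\D\to X$, with image not in $D$, such that $\ord_zf^*D_i\ge m_i$ whenever $f(z)\in D_i$. Chains of these discs define the orbifold Kobayashi pseudodistance \cite{Cam,CW}. Campana's conjecture, in its metric form, predicts hyperbolicity modulo a proper Zariski closed subset when $K_X+\Delta$ is big.

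\begin{theorem}\label{orbifold}
Let $X,D,Z$ be as in the Main Theorem. There are constants $\ell$ and $c$ such that, if all $m_i\ge\ell$, every orbifold disc with $f(0)\notin Z$ satisfies
\[
T_f(r)\le c\Big(\lambda_Z(f(0))+\log\frac2{1-r}\Big)\quad(0<r<1),\qquad
\|f'(0)\|\le c\,e^{c\lambda_Z(f(0))}.
\]
In particular, $(X,\Delta)$ is hyperbolic modulo $Z$.
\end{theorem}

In dimension two this gives the conclusion of \cite[Theorem 4]{RW} for every pair of log general type, with no map to a toric variety, and for discs as well as entire curves.

\medskip
\noindent{\bf Remarks.}
\begin{enumerate}
\item On an open surface, $d_U$ can degenerate along a hyperbolic curve. Remove from the Fermat quintic surface three points of one of its lines. The pseudodistance does not change \cite{CO}, so it still vanishes along the thrice punctured line.
\item We do not prove Vojta's abc conjecture in dimension at least three. Our constants $c$ and $\ell$ are not effective, and we obtain neither the sharp coefficient in (i) nor the full range of multiplicities in Theorem \ref{orbifold}.
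\end{enumerate}

In higher dimension the method reduces Lang's conjecture for fibred varieties to its purely algebraic part.

\begin{theorem}\label{fibred}
Let $M$ be a smooth projective variety of general type. Suppose that there is a dominant rational map from $M$ to a smooth projective pseudo-Kobayashi hyperbolic variety $S$ with $\dim S\ge\dim M-2$. Then $M$ is pseudo-Kobayashi hyperbolic if and only if its rational and elliptic curves are not Zariski dense.
\end{theorem}

\begin{theorem}\label{threefold}
Let $M$ be a smooth projective threefold of general type whose rational and elliptic curves are not Zariski dense. If $M$ dominates a curve or a surface of general type, or if its Albanese map is not surjective, then $M$ is pseudo-Kobayashi hyperbolic.
\end{theorem}

Section \ref{motivation} proves a Schwarz lemma along the boundary and illustrates it on algebraic curves. Section \ref{disc} develops Nevanlinna theory on the disc with uniform constants. The abc theorem for discs near the boundary is in Section \ref{abcsection}. The Main Theorem and Theorems \ref{lang} and \ref{orbifold} are proved in Section \ref{mainproof}, and Theorems \ref{fibred} and \ref{threefold} in Section \ref{fibredsection}.

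\section{Motivation through the algebraic case}\label{motivation}

\subsection{The algebraic case}
For a hyperbolic Riemann surface $\cY$, let $\mu_{\cY}$ be $1/2\pi$ times the area form of its complete metric of curvature $-1$. If $\cY$ has genus $g$ and $n$ punctures, then $\int\mu_{\cY}=2g-2+n$.

We use the following setting throughout.
\begin{itemize}
\item[$(*)$] $M\subset\PP^N$ is a smooth projective variety, $X\subset M$ is a smooth closed surface, possibly disconnected, with $K_M|_X=K_X$, and $B$ is an effective divisor on $M$. Near each point of $\Gamma=B\cap X$, the divisor $B$ has equation $u=0$ or $uv=0$, where $u,v$ are local holomorphic functions on $M$ that restrict to coordinates on $X$.
\end{itemize}
In the applications $X$ is $M$ itself or a smooth fibre of a morphism. The curve $\Gamma$ is nodal. Write $\Gamma^\circ$ for its smooth locus, $\Gamma_i$ for its irreducible components, and $\Gamma_i^\circ=\Gamma_i\cap\Gamma^\circ$.

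Call $B$ \emph{full} if $B\ge H_1+\dots+H_{2N+1}$, where the $H_k$ are cut out by hyperplanes in general position. We use the following theorem of Dufresnoy \cite{Duf} (see also \cite{Green}): \emph{any sequence of holomorphic maps from $\D$ to the complement of $2N+1$ hyperplanes in general position has a subsequence that converges locally uniformly to a map $\D\to\PP^N$.}

\begin{lemma}\label{schwarz}
Assume $(*)$ with $B$ full, and let $0<\delta<1$. There are a continuous semipositive $(1,1)$-form $\beta$ on $M$ and open neighbourhoods $U\supset X$ and $V\supset\Gamma$ in $M$ such that:
\begin{itemize}
\item[(a)] $\int_{\Gamma_i}\beta\ge(1-\delta)(K_M+B)\cdot\Gamma_i>0$ for every $i$;
\item[(b)] if $\cY$ is a hyperbolic Riemann surface and $f:\cY\to U\setminus B$ is holomorphic, then $f^*\beta\le\mu_{\cY}$ on $f^{-1}(V)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $\Gamma_i$ lies in at most one $H_k$. The others, at least four in number, meet it at distinct nodes of $\Gamma$. Hence $\Gamma_i^\circ$ is hyperbolic, and adjunction gives
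\[
\int_{\Gamma_i^\circ}\mu_{\Gamma^\circ}=(K_X+\Gamma)\cdot\Gamma_i=(K_M+B)\cdot\Gamma_i .
\]
Choose a continuous function $\theta:\Gamma^\circ\to[0,1-\delta/2]$ with compact support such that $\theta\mu_{\Gamma^\circ}$ has at least $1-\delta$ times this mass on each component. On $\Gamma^\circ$ write $\theta\mu_{\Gamma^\circ}=\chi\omega$. Extend $\chi$ by zero at the nodes, and then to a continuous nonnegative function on $M$. The form $\beta=\chi\omega$ satisfies (a).

Suppose that (b) fails for all $U$ and $V$. Passing to universal covers, we obtain maps $h_j:\D\to M\setminus B$ with
\[
\sup_{\D}\dist(h_j,X)\to0,\qquad \dist(h_j(0),\Gamma)\to0,\qquad h_j^*\beta>\mu_{\D}\ \text{ at }0.
\]
By Dufresnoy's theorem we may assume that $h_j\to h:\D\to X$. Then $h(0)\in\Gamma$, and $h^*\beta\ge\mu_\D$ at $0$. In particular, $h$ is nonconstant.

Let $z$ be any point with $h(z)\in\Gamma$. If $h(z)$ were a node, then $u\circ h$ and $v\circ h$ would vanish at $z$. They are limits of functions without zeros, so by Hurwitz's theorem both would vanish near $z$, and $h$ would be constant. Thus $h(z)\in\Gamma^\circ$. The same theorem, applied to $u\circ h$, shows that a neighbourhood of $z$ is mapped into $\Gamma$. The set $h^{-1}(\Gamma)$ is therefore open, closed and nonempty, and $h(\D)\subset\Gamma^\circ$. The Schwarz--Pick lemma now gives
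\[
h^*\beta\le(1-\delta/2)\,h^*\mu_{\Gamma^\circ}\le(1-\delta/2)\,\mu_\D,
\]
a contradiction.
\end{proof}

The lemma yields Vojta's inequality for algebraic curves that concentrate along the boundary.

\begin{proposition}\label{algebraic}
Assume $(*)$ with $M=X$ and $B$ full. Let $f_j:C_j\to X$ be nonconstant maps from compact Riemann surfaces of genus $g_j$, with images not in $B$, and put $d_j=\int f_j^*\omega$. If the currents $(f_j)_*[C_j]/d_j$ converge to a current supported on $B$, then
\[
\deg f_j^*(K_X+B)\le 2g_j-2+\#f_j^{-1}(B)+o(d_j).
\]
\end{proposition}

\begin{proof}
By the support theorem \cite[III.2]{Dem}, a closed positive current of bidimension $(1,1)$ supported on a curve is a nonnegative combination of its components. So the limit is $\sum t_i[\Gamma_i]$ with $t_i\ge0$. The surface $\cY_j=C_j\setminus f_j^{-1}(B)$ is hyperbolic, because $X\setminus B$ contains no entire curve. Take $\beta$ and $V$ from Lemma \ref{schwarz}. The area of $f_j$ outside $V$ is $o(d_j)$, so
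\[
2g_j-2+\#f_j^{-1}(B)=\int\mu_{\cY_j}\ge\int f_j^*\beta-o(d_j)
\ge(1-\delta)\deg f_j^*(K_X+B)-o(d_j).
\]
Let $\delta\to0$.
\end{proof}

\subsection{Motivation for the proof of the Main Theorem}
Since $\#f_j^{-1}(B)\le\deg f_j^*B$, Proposition \ref{algebraic} gives $\deg f_j^*K_X\le o(d_j)$. This cannot happen if $K_X$ is the sum of an ample $\Q$-divisor and an effective one supported on $B$.

We shall argue in the same way with a sequence of discs violating the Main Theorem. The results on entire curves force their area to concentrate along a fixed divisor. Jensen's formula for the Poincar\'e metric then replaces the Gauss--Bonnet formula. Its term at the centre has the favourable sign, because puncturing the disc increases the metric. This is why the final estimate does not involve $f'(0)$.

\section{Nevanlinna theory and currents on the disc}\label{disc}

\subsection{Weighted discs and Jensen's formula}
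Let $M\subset\PP^N$ be smooth and projective. A \emph{weighted disc} is a pair $(f,r)$, where $f$ is a holomorphic map from a neighbourhood of $\overline\D$ to $M$ and $0\le r<1$. Put
\[
\psi(t)=\min\Big\{1,\frac{1-t^2}{1-r^2}\Big\},\qquad
w(z)=\int_{|z|}^1\psi(t)\frac{dt}t,\qquad \kappa=1+\log\frac1{1-r^2}.
\]
The measure $d\nu=-\psi'\,dt$ is the probability measure $2t\,dt/(1-r^2)$ on $[r,1]$. We have $w(z)=\int\log^+(t/|z|)\,d\nu(t)$ and $\int\log\psi\,d\nu=-1$. In particular,
\begin{equation}\label{wcompare}
\log^+\frac r{|z|}\le w(z)\le\log\frac1{|z|}.
\end{equation}
From $\psi\ge1-t^2$ we also get
\begin{equation}\label{wlower}
w(z)\ge\log\frac1{|z|}-\frac12,\qquad w(z)\ge\frac{(1-|z|^2)^2}4 .
\end{equation}

Let $\Av$ denote the mean over the annulus $r<|z|<1$ for Lebesgue measure, and let $dd^c=\frac i{2\pi}\partial\bar\partial$. Integrating Jensen's formula on $|z|\le t$ against $\nu$ gives
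\begin{equation}\label{jensen}
\int_\D w\,dd^c\varphi=\tfrac12\big(\Av\varphi-\varphi(0)\big).
\end{equation}

Write $a(t)$ for the area of $f$ on $|z|<t$, $a_K(t)$ for the part of this area over a set $K\subset M$, and $b(t)$ for the length of $f$ on $|z|=t$. Define
\[
\cT=\int_0^1a\psi\,\frac{dt}t=\int_\D w\,f^*\omega,\qquad
\cT^K=\int_0^1a_K\psi\,\frac{dt}t,\qquad
\cL=\int_0^1b\psi\,\frac{dt}t .
\]
For an effective divisor $E$ with $f(0)\notin E$, put
\[
\cT_E=\int_\D w\,f^*c_1(E),\qquad \cN^{(1)}(E)=\sum_{z\in\D,\ f(z)\in E}w(z),
\]
where $c_1(E)$ is the curvature form of the chosen metric. Apply \eqref{jensen} to $\log\|\sigma_E\circ f\|^2\le0$. The Poincar\'e--Lelong formula gives the first main theorem in the form
\begin{equation}\label{FMT}
0\le\cN^{(1)}(E)\le\sum_{z\in\D}w(z)\ord_zf^*E\le\cT_E+\lambda_E(f(0)).
\end{equation}

\subsection{The derivative and the boundary length}

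\begin{lemma}\label{length}
There is a constant $c_0$, depending only on $N$, such that every weighted disc satisfies
\begin{itemize}
\item[(a)] $\|f'(0)\|\le c_0\,e^{2\cT+1}$;
\item[(b)] $\cL\le\epsilon\cT+\dfrac\pi{2\epsilon}\big(\log(1+4\cT)+\kappa\big)+2\pi c_0+2$ for all $\epsilon>0$.
\end{itemize}
\end{lemma}

\begin{proof}
There is a $c_0$ such that $\|h'(0)\|\le c_0$ for all holomorphic $h:\D\to\PP^N$ of area at most $1/2$. Otherwise Brody's lemma would give an entire curve of area at most $1/2$. But an entire curve of finite area is rational, and so has area at least one.

Let $t_0\in(0,1]$ be the largest radius with $a(t_0)\le1/2$. Then
\begin{equation}\label{small}
\|f'(z)\|\le\frac{c_0}{t_0-|z|}\qquad(|z|<t_0).
\end{equation}
By \eqref{wlower} we have $2\cT\ge w(t_0)\ge\log(1/t_0)-1/2$, which proves (a).

For (b) we split the integral into three parts. By \eqref{small}, the interval $[0,t_0/2]$ contributes at most $2\pi c_0$. The Cauchy--Schwarz inequality gives $b^2\le2\pi ta'$, so $[t_0/2,t_0]$ contributes at most $(\pi\log2)^{1/2}<2$. If $t_0<1$, then $a(t_0)=1/2$, and on $[t_0,1]$ we use
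\[
b\le\epsilon a+\frac{b^2}{4\epsilon a}\le\epsilon a+\frac{\pi t a'}{2\epsilon a}.
\]
Integration by parts and concavity of the logarithm give
\begin{align*}
\int_{t_0}^1\psi\,\frac{a'}a\,dt&=\int_{t_0}^1\log(2a)\,d\nu
\le\int\log\frac{1+2a\psi}{\psi}\,d\nu\\
&\le\log\Big(1+\frac{4\cT}{1-r^2}\Big)+1\le\log(1+4\cT)+\kappa .\qedhere
\end{align*}
\end{proof}

\subsection{The area of a punctured disc}
The next lemma takes the place of the logarithmic derivative lemma.

\begin{lemma}\label{area}
Let $P\subset\D\setminus\{0\}$ be finite and put $\cH=\int w\,\mu_{\D\setminus P}$. Then $\cH$ is finite and
\[
\cH\le\sum_{z\in P}w(z)+\tfrac12\log\cH+2\kappa .
\]
\end{lemma}

\begin{proof}
Let $\rho\,|dz|$ be the Poincar\'e metric of $\D\setminus P$. Its cusps have finite area and lie away from the pole of $w$. Near the unit circle, $\rho$ is comparable to $(1-|z|)^{-1}$ and $w=O((1-|z|)^2)$. Hence $\cH<\infty$ and $\log\rho$ is integrable. As currents on $\D$,
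\[
dd^c\log\rho^2=\mu_{\D\setminus P}-\sum_{z\in P}\delta_z .
\]
The Schwarz--Pick lemma gives $\rho(0)\ge2$. So \eqref{jensen} yields
\[
\cH-\sum_{z\in P}w(z)\le\tfrac12\Av\log\rho^2-\log2 .
\]
By concavity,
\[
\Av\log(w\rho^2)\le\log\Av(w\rho^2)\le\log\frac{2\cH}{1-r^2}\le\log\cH+\kappa .
\]
Since $\Av\log(1-|z|^2)=-\kappa$, the second bound in \eqref{wlower} gives $-\Av\log w\le2\kappa+\log4$. The lemma follows from these three inequalities.
\end{proof}

\subsection{Limit currents}
For a sequence of weighted discs $(f_j,r_j)$, we add the index $j$ to the quantities above. The sequence is \emph{unbounded} if $\cT_j/\kappa_j\to\infty$. The positive currents
\[
\Phi_j(\alpha)=\frac1{\cT_j}\int_\D w_j\,f_j^*\alpha
\]
have mass one. If the sequence is unbounded and $\Phi_j\to\Phi$, we call $\Phi$ its \emph{limit current}. Every unbounded sequence has a subsequence with a limit current.

Lemma \ref{length}(b) shows that $\cL_j=o(\cT_j)$ for an unbounded sequence. By Stokes' theorem, $\Phi_j(d\gamma)=O(\cL_j/\cT_j)$ for each smooth $1$-form $\gamma$. Thus $\Phi$ is closed and positive, with $\Phi(\omega)=1$. We write $E\cdot\Phi=\Phi(c_1(E))$ for a $\Q$-divisor $E$. This number is positive if $E$ is ample. If $E$ is an effective divisor with $\lambda_E(f_j(0))=o(\cT_j)$, then \eqref{FMT} gives
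\begin{equation}\label{limitFMT}
0\le\limsup_{j\to\infty}\frac{\cN_j^{(1)}(E)}{\cT_j}\le E\cdot\Phi .
\end{equation}
We say that the discs \emph{tend to} a closed set $X\subset M$ if $\sup_{\D}\dist(f_j,X)\to0$.

An \emph{Ahlfors current} is a limit of currents of integration on holomorphic discs, divided by their areas, along a sequence for which the ratio of boundary length to area tends to zero.

\begin{theorem}[Duval \cite{Duval}]\label{duval}
If an Ahlfors current on a compact Hermitian manifold has positive mass on a compact set $K$, then some entire curve meets $K$ in a set of positive area.
\end{theorem}

\begin{proposition}\label{support}
Let $\Phi$ be the limit current of discs that tend to a Zariski closed set $X\subset M$. If a closed set $\Gamma$ contains every entire curve of $X$, then $\Supp\Phi\subset\Gamma$.
\end{proposition}

\begin{proof}
Suppose not. Take a closed ball $K$, disjoint from $\Gamma$, around a point of $\Supp\Phi$. There is an $\eta>0$ with $\cT_j^K\ge2\eta\cT_j$ for large $j$. Put $k_j=\eta\cT_j/(2\cL_j)$, so that $k_j\to\infty$ and $\cT_j^K-\eta\cT_j-k_j\cL_j>0$. At some radius $t_j$, the map $f_j$ therefore satisfies
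\[
a_K(t_j)>\eta\,a(t_j)+k_j\,b(t_j).
\]
A subsequence of the discs $f_j(t_jz)$ defines an Ahlfors current, supported on $X$, with mass at least $\eta$ on $K$. By Theorem \ref{duval}, some entire curve has positive area in $K\cap X$. By the identity theorem it lies in $X$, hence in $\Gamma$. This is impossible, since it meets $K$.
\end{proof}

We now state the two results that we take from \cite{GHX}.

\begin{theorem}[Guo--Hou--Xie]\label{GHX}
Let $X$ be a smooth projective surface.
\begin{itemize}
\item[(a)] If $X$ is of general type, it has finitely many rational and elliptic curves, and every entire curve lies in one of them.
\item[(b)] Let $D$ be a simple normal crossing divisor with $K_X+D$ big. There is a divisor $Z_0\supset D$ with the following property. For every compact $K\subset X\setminus Z_0$ and every $\eta>0$ there is a constant $C$ such that each map $f$, holomorphic near $\overline\D$ and with image not in $D$, satisfies
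\[
a_K(1)\le\eta\,a(1)+C\big(1+b(1)+n(1)\big).
\]
Here $n(t)$ is the number of distinct points of $f^{-1}(D)$ in $|z|<t$.
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 1.1]{GHX}, where the finiteness is deduced from work of OpenAI. Part (b) is in \cite[\S21.3]{GHX} and is restated in \cite[\S1.3]{GHX2}.

As in \cite{GHX}, a ramified cover removes the constant term. Suppose that $f(0)\notin D$. Apply (b) to $z\mapsto f(tz^d)$, divide by $d$ and let $d\to\infty$. This gives $a_K(t)\le\eta a(t)+C(b(t)+n(t))$ for $0<t\le1$. For a weighted disc we obtain
\begin{equation}\label{away}
\cT^K\le\eta\cT+C\big(\cL+\cN^{(1)}(D)\big).
\end{equation}

\section{The abc theorem for discs near the boundary}\label{abcsection}

The following analogue of Proposition \ref{algebraic} needs no positivity of $K_M+B$ and does not use Theorem \ref{GHX}.

\begin{theorem}\label{abc}
Assume $(*)$. Let $(f_j,r_j)$ be an unbounded sequence of weighted discs in $M$ that tend to $X$, with $f_j(0)\notin B$. If it has a limit current $\Phi$ supported on $\Gamma=B\cap X$, then
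\[
(K_M+B)\cdot\Phi\le\liminf_{j\to\infty}\frac{\cN_j^{(1)}(B)}{\cT_j}.
\]
\end{theorem}

\begin{proof}
Suppose first that $B$ is full. Fix $\delta$ and take $\beta,U,V$ from Lemma \ref{schwarz}. By the support theorem, $\Phi=\sum t_i[\Gamma_i]$ with $t_i\ge0$ not all zero. Hence
\[
\Phi(\beta)\ge(1-\delta)(K_M+B)\cdot\Phi>0 .
\]
The set $P_j=\D\cap f_j^{-1}(B)$ is finite and does not contain $0$. Put $\cH_j=\int w_j\,\mu_{\D\setminus P_j}$. For large $j$ the map $f_j$ sends $\D\setminus P_j$ into $U\setminus B$. Choose $C$ with $\beta\le C\omega$. Lemma \ref{schwarz}(b) gives
\[
\int_\D w_j\,f_j^*\beta\le\cH_j+C\,\cT_j^{M\setminus V}.
\]
The last term is $o(\cT_j)$, because the compact set $M\setminus V$ misses $\Supp\Phi$. Therefore
\[
\liminf_{j\to\infty}\cH_j/\cT_j\ge\Phi(\beta)>0.
\]
In particular $\cH_j\to\infty$ and $\kappa_j=o(\cH_j)$. Lemma \ref{area} now gives $\cN_j^{(1)}(B)\ge(1-o(1))\cH_j$. Letting $\delta\to0$ proves the assertion when $B$ is full.

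In general, pass to a subsequence that realizes the lower limit and for which $f_j(0)$ converges to a point $x$. Let $H$ be the sum of $2N+1$ general hyperplane sections. Then $x\notin H$, and by Bertini's theorem the full divisor $B+H$ satisfies $(*)$. The first case and \eqref{limitFMT} give
\[
(K_M+B+H)\cdot\Phi\le\liminf_{j\to\infty}\frac{\cN_j^{(1)}(B)+\cN_j^{(1)}(H)}{\cT_j}
\le\liminf_{j\to\infty}\frac{\cN_j^{(1)}(B)}{\cT_j}+H\cdot\Phi .\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}

\begin{proof}[Proof of the Main Theorem]
By Kodaira's lemma, $K_X+D\sim_\Q A_0+F_0$ with $A_0$ ample and $F_0$ effective. If $D\ne0$, put $Z=Z_0\cup\Supp F_0$, with $Z_0$ from Theorem \ref{GHX}(b). If $D=0$, let $Z$ be the union of the rational and elliptic curves, which is a finite union by Theorem \ref{GHX}(a). In this case too we can arrange $\Supp F_0\subset Z$. Indeed, the morphism to the canonical model contracts only rational curves, and $F_0$ can be chosen exceptional for it.

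We claim that there is a constant $c_1$ such that every weighted disc in $X$ with $f(0)\notin Z$ satisfies
\begin{equation}\label{weighted}
\cT\le c_1\big(\cN^{(1)}(D)+\lambda_Z(f(0))+\kappa\big).
\end{equation}

Let $\pi:X'\to X$ be a composition of blow-ups of points over $Z$ such that the reduced divisor $B=\pi^{-1}(Z)$ has simple normal crossings. Write $B=D'+B'$, where $D'$ is the reduced preimage of $D$. By the logarithmic ramification formula, $K_{X'}+D'-\pi^*(K_X+D)$ is effective and exceptional. Moreover, $\pi^*A_0$ becomes ample when a suitable effective exceptional $\Q$-divisor is subtracted. Hence
\begin{equation}\label{kodaira}
K_{X'}+D'\sim_\Q A+F,\qquad A\text{ ample},\quad F\ge0,\quad\Supp F\subset B.
\end{equation}
Fix a projective embedding of $X'$, with Fubini--Study form $\omega'$. Then $\pi^*\omega\le C\omega'$ for some $C$, and the two forms are comparable on compact subsets of $X'\setminus B$.

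Suppose that \eqref{weighted} fails with $c_1=j$ for a weighted disc $(f_j,r_j)$, for every $j$. Let $g_j$ be the lift of $f_j$ to $X'$. We mark the quantities attached to $(g_j,r_j)$ with a prime. Since $\cT_j\le C\cT_j'$,
\begin{equation}\label{negligible}
\cN_j^{(1)}(D)+\lambda_Z(f_j(0))+\kappa_j=o(\cT_j').
\end{equation}
So the sequence $(g_j,r_j)$ is unbounded, and we may assume that it has a limit current $\Phi$. Every effective divisor $E$ supported on $B$ is bounded by a multiple of $\pi^*Z$. Thus $\lambda_E(g_j(0))=o(\cT'_j)$, and \eqref{limitFMT} applies to $E$.

We show that $\Supp\Phi\subset B$. If $D=0$, every entire curve of $X'$ lies in $B$ by Theorem \ref{GHX}(a), and we apply Proposition \ref{support}. If $D\ne0$, let $K\subset X'\setminus B$ be compact. We have $\cL_j=O(\cL_j')=o(\cT'_j)$. By \eqref{away} and \eqref{negligible}, for every $\eta>0$,
\[
\cT_j^{\pi(K)}\le C\eta\,\cT_j'+o(\cT_j').
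\]
Since $\omega'$ and $\pi^*\omega$ are comparable on $K$, it follows that $(\cT_j')^K=o(\cT_j')$. This proves the inclusion. If $B$ is empty, it already contradicts $\Phi(\omega')=1$.

Apply Theorem \ref{abc} on $X'$. A point of $g_j^{-1}(B)$ lies in $f_j^{-1}(D)$ or in $g_j^{-1}(B')$. Points of the first kind contribute $o(\cT'_j)$ by \eqref{negligible}, and \eqref{limitFMT} bounds the contribution of the others. We obtain
\[
(K_{X'}+B)\cdot\Phi\le B'\cdot\Phi,\qquad\text{that is,}\qquad(K_{X'}+D')\cdot\Phi\le0 .
\]
On the other hand $A\cdot\Phi>0$, and $F\cdot\Phi\ge0$ by \eqref{limitFMT}. This contradicts \eqref{kodaira}, and \eqref{weighted} is proved.

Now let $f,r,R$ be as in the statement, and consider the weighted disc $(f(Rz),r/R)$. By \eqref{wcompare},
\[
T_f(r)\le\cT,\qquad\cN^{(1)}(D)\le N_f^{(1)}(D,R).
\]
Also $\kappa\le2\log(2R/(R-r))$, so \eqref{weighted} gives (i). For (ii), apply \eqref{weighted} and Lemma \ref{length}(a) to $(f(Rz),0)$.
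\end{proof}

To pass from derivatives to distances we use a standard observation. Let $\mathcal F$ be a family of holomorphic discs that is stable under the automorphisms of $\D$. Let $\xi\ge0$ be a continuous function on the target such that
\begin{equation}\label{metric}
\xi(f(0))\,\|f'(0)\|\le1\qquad(f\in\mathcal F).
\end{equation}
Then each $f\in\mathcal F$ decreases lengths from the Poincar\'e metric to the pseudometric $\xi\|\cdot\|$. Hence the pseudodistance defined by chains of discs in $\mathcal F$ dominates the length pseudodistance of $\xi\|\cdot\|$. In particular, it separates a point where $\xi>0$ from every other point.

\begin{proof}[Proof of Theorem \ref{orbifold}]
Let $f$ be an orbifold disc with $f(0)\notin Z$, and let $0\le r<R<1$. By \eqref{FMT}, the weighted disc $(f(Rz),r/R)$ satisfies
\[
\ell\,\cN^{(1)}(D)\le\cT_D+\lambda_D(f(0))\le c_2\big(\cT+\lambda_Z(f(0))+1\big),
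\]
with $c_2$ independent of $f$, $r$, $R$ and $\ell$. If $\ell\ge2c_1c_2$, then \eqref{weighted} gives
\[
\cT\le(2c_1+1)\big(\lambda_Z(f(0))+\kappa\big).
\]
Letting $R\to1$ proves the bound for $T_f(r)$. Taking $r=0$ and using Lemma \ref{length}(a) proves the bound for $f'(0)$. Thus \eqref{metric} holds for orbifold discs with $\xi=c^{-1}\|\sigma_Z\|^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lang}]
Write the surface as $X\setminus D$, with $(X,D)$ as in the Main Theorem. By (ii), the discs in $X\setminus D$ satisfy \eqref{metric} with $\xi=e^{-c}\|\sigma_Z\|^c$. This proves the first assertion.

Let $D=0$, and let $Z$ be the union of the rational and elliptic curves. The pseudodistance vanishes on each of them, hence on each connected component of $Z$. Conversely, let $d_X(x,y)=0$ with $x\ne y$. Then $x,y\in Z$. A path between different connected components of $Z$ crosses a compact shell of fixed width around one of them, on which $\xi$ has a positive minimum. So $x$ and $y$ lie in the same component.
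\end{proof}

\section{Fibred varieties}\label{fibredsection}

\begin{proof}[Proof of Theorem \ref{fibred}]
The condition is necessary because $d_M$ vanishes on rational and elliptic curves. Assume that these curves lie in a proper Zariski closed set $W$. Write $K_M\sim_\Q A_0+F_0$ with $A_0$ ample and $F_0$ effective.

By Hironaka's theorem there is a composition $\pi:M'\to M$ of blow-ups with smooth centres such that the rational map becomes a morphism $p:M'\to S$, and such that the exceptional locus and $\pi^{-1}(W\cup\Supp F_0)$ lie in a simple normal crossing divisor $B$. As in \eqref{kodaira},
\begin{equation}\label{kodaira2}
K_{M'}\sim_\Q A+F,\qquad A\text{ ample},\quad F\ge0,\quad \Supp F\subset B .
\end{equation}
Every rational or elliptic curve of $M'$ lies in $B$.

By generic smoothness there is a dense Zariski open set $S^\circ\subset S$ over which $p$ and its restrictions to all strata of $B$ are smooth. Shrink $S^\circ$ so that $S$ is hyperbolic modulo $S\setminus S^\circ$. Put $\Omega=p^{-1}(S^\circ)\setminus B$. We claim that $\|f'(0)\|$ is bounded for holomorphic maps $f:\D\to M'$ with $f(0)$ in a given compact subset of $\Omega$.

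Otherwise there are discs $h_j$ with $h_j(0)\to x\in\Omega$ and $\|h_j'(0)\|\to\infty$. Put
\[
\epsilon_j=\|h_j'(0)\|^{-1/2},\qquad f_j(z)=h_j(\epsilon_jz),\qquad s=p(x),\qquad X=p^{-1}(s).
\]
The pseudodistance $d_S$ is continuous and does not increase under holomorphic maps. Hence $d_S(p(f_j(z)),s)\to0$ uniformly on $\D$. Since $S$ is compact and $d_S(\cdot,s)$ vanishes only at $s$, the discs $f_j$ tend to $X$. Moreover $\|f_j'(0)\|\to\infty$, so the sequence $(f_j,0)$ is unbounded by Lemma \ref{length}(a). We may assume that it has a limit current $\Phi$.

The fibre $X$ is smooth, $K_X=K_{M'}|_X$, and no component of $X$ lies in $B$. By \eqref{kodaira2}, its components are of general type. If $\dim X\le1$, then $X$ contains no entire curve, and Proposition \ref{support} gives $\Phi=0$, which is absurd.

If $\dim X=2$, then $(M',X,B)$ satisfies $(*)$. By Theorem \ref{GHX}(a), every entire curve of $X$ lies in $B$. Proposition \ref{support} shows that $\Phi$ is supported on $B\cap X$. Since $f_j(0)\to x\notin B$, Theorem \ref{abc} and \eqref{limitFMT} give
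\[
(K_{M'}+B)\cdot\Phi\le B\cdot\Phi,\qquad F\cdot\Phi\ge0 .
\]
With \eqref{kodaira2} this yields $A\cdot\Phi\le0$, a contradiction. The claim is proved.

The map $\pi$ identifies $\Omega$ with a dense Zariski open subset of $M$, and every disc in $M$ centred there lifts to $M'$. By the claim, there is a continuous function $\xi\ge0$ on $M$, positive exactly on $\pi(\Omega)$, such that \eqref{metric} holds for all discs in $M$. So $M$ is hyperbolic modulo $M\setminus\pi(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefold}]
By Theorem \ref{fibred}, it suffices to show that $M$ dominates a smooth projective pseudo-Kobayashi hyperbolic variety of positive dimension. A smooth curve of general type is hyperbolic, and a smooth surface of general type is covered by Theorem \ref{lang}.

Suppose that the Albanese map is not surjective. Its image generates the Albanese variety, so it is not a translate of an abelian subvariety. By Ueno's theorem \cite[Theorem 10.9]{Ueno}, the image maps onto a subvariety $Y$ of general type and positive dimension in a quotient abelian variety. Yamanoi's theorem \cite{Yam} says that such a subvariety is pseudo-Kobayashi hyperbolic. So is a resolution of $Y$, since the map to $Y$ does not increase the pseudodistance and is an isomorphism over a dense Zariski open set.
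\end{proof}

\end{document}
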